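\documentclass{siamart190516}
\usepackage{amsmath,amssymb,algorithm,algorithmic}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\i{\mathrm{i}}
\def\tr{\mathrm{tr}}
\def\gr{\mathrm{gr}}
\def\diag{\mathrm{diag}}
\def\dist{\mathrm{dist}}
\def\re{\mathrm{Re}\,}
\def\im{\mathrm{Im}\,}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cY{\mathcal{Y}}
\def\cO{\mathcal{O}}
\newcommand{\mat}[1]{\begin{bmatrix}#1\end{bmatrix}}
\newcommand{\smat}[1]{\left[\begin{smallmatrix}#1\end{smallmatrix}\right]}

\title{Strongly backward stable computation of the Hamiltonian Schur form via regularization and scaled defect correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the computation of the Hamiltonian Schur form in $\cO(n^3)$ operations with a backward error that is Hamiltonian and of the order of the unit roundoff. This problem goes back to Paige and Van Loan and is known as Van Loan's curse. We solve it by a reduction to the unstructured Schur decomposition. All arithmetic is done in working precision, and the number of decompositions is bounded in terms of the precision alone. Given a real Hamiltonian matrix, a randomized algorithm finds the exact Hamiltonian Schur form of a nearby real Hamiltonian matrix, unless some nearby real Hamiltonian matrix has no such form. For the matrices of linear-quadratic control, the algorithm is deterministic and needs no assumption on the spectrum. Another deterministic variant treats every real Hamiltonian matrix, including the positive-definite ones, at the price of a complex form and a complex backward error. No condition number appears in the error bounds.
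\end{abstract}

\section{Introduction}
Let $I$ be the identity matrix of order $n$, and put
\begin{equation}\label{eq:H}
J=\mat{0&I\\-I&0},\qquad M=\mat{Q&A^T\\A&G},\qquad H=JM=\mat{A&G\\-Q&-A^T},
\end{equation}
where $Q$ and $G$ are symmetric. Matrices $H$ of this form are called \emph{Hamiltonian}. They describe linear conservative systems, and their invariant subspaces solve the Riccati equations of optimal and robust control \cite{LancR95}. A similarity transformation with a \emph{symplectic} matrix $U$, that is, one with $U^TJU=J$, keeps the structure and acts on $M$ by congruence.

Two normal forms are central to the real Hamiltonian eigenvalue problem. If $M$ is positive definite, the eigenvalues of $H$ are purely imaginary, and Williamson's theorem \cite{Will36} diagonalizes $M$ by a symplectic congruence. Son, Absil, Gao, and Stykel \cite{SAGS21} compute the smallest of the resulting symplectic eigenvalues by trace minimization; see \cite{ShanS26,WangXL26} for later methods. If, on the contrary, $H$ has no purely imaginary eigenvalue, Paige and Van Loan \cite{PaigV81} proved that
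\begin{equation}\label{eq:HSF}
U^THU=\mat{T&N\\0&-T^T},\qquad N=N^T,
\end{equation}
for an orthogonal symplectic $U$ and a quasi-triangular $T$ with eigenvalues in the open left half-plane. This is the \emph{Hamiltonian Schur form}.

Paige and Van Loan also raised the question of how to compute \eqref{eq:HSF}. One wants an algorithm that costs $\cO(n^3)$ operations and is \emph{strongly backward stable} \cite{Bunc87}, which means that its result is exact for a Hamiltonian matrix close to $H$ on the scale of the unit roundoff $u$. For skew-Hamiltonian matrices such an algorithm is classical \cite{VanL84,BennKM05}, and it is the last stage of the method in \cite{SAGS21}. For Hamiltonian matrices the problem became known as Van Loan's curse.

Many methods meet part of the requirement. The QR algorithm, as used by Laub \cite{Laub79}, has a small backward error that is not Hamiltonian. Van Loan's method \cite{VanL84} gives eigenvalues with a backward error of order $\sqrt u$. The SR algorithm \cite{BunsM86} keeps the structure but uses nonorthogonal transformations. Byers' Hamiltonian QR algorithm \cite{Byer86} solves the problem when $G$ or $Q$ has rank one, and Ammar and Mehrmann \cite{AmmaM91} explained why it is hard to extend. The symplectic URV method \cite{BennMX98} computes exactly paired eigenvalues, but not the form \eqref{eq:HSF}. The closest earlier work is that of Chu, Liu, and Mehrmann \cite{ChuLM07}, whose algorithm computes \eqref{eq:HSF} at cubic cost. Its strong backward stability for eigenvalues away from the imaginary axis is supported by experiments, without a complete error analysis. Its difficulties with clustered eigenvalues led to the block method in \cite{MehrSW09}. We know of no earlier method of cubic cost that is proved to be strongly backward stable without restrictions on rank or conditioning.

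The difficulty is visible in the Riccati equation
\begin{equation}\label{eq:Ric}
\cR(Y):=Q+A^TY+YA+YGY=0.
\end{equation}
A bounded \emph{symmetric} $Y$ with a residual of order $u$ yields \eqref{eq:HSF}. The QR algorithm delivers such a residual, but the skew-symmetric part of its solution may be of order $u/s$, where $s$ is the smallest singular value of the linearized equation. Discarding that part leaves a residual of order $u+(u/s)^2$. The usual guarantees for Newton refinement also need $s\gtrsim\sqrt u$ \cite{Demm87}. However, $s$ can be smaller than $u$ even when $H$ is far, on the scale of $u$, from having an imaginary eigenvalue (Remark~\ref{rem:shift}).

In this paper we remove both obstacles, in three steps. (i)~We show that a very small Hamiltonian perturbation, of size $\gamma$, lowers the sensitivity of the stable invariant subspace to $\cO(n/\gamma)$ throughout a ball of unstructured perturbations. In general a random multiple of $J$ does this (Theorem~\ref{thm:shift}), and in two important cases a fixed perturbation does (Corollary~\ref{cor:det}). (ii)~We show that the nonsymmetric part of $Y$ can then be driven to zero in working precision while the residual stays of order $u$ (Theorems~\ref{thm:scaled} and~\ref{thm:refine}). (iii)~We combine these facts into Algorithm~\ref{alg:main} and prove that it is strongly backward stable at cubic cost (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).

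Several ingredients come from earlier work. Correcting a Riccati solution by solving another Riccati equation is due to Mehrmann and Tan \cite{MehrT88}. Block scaling of the Schur method appears in \cite{KennLW89}, and bounded graph representations of Lagrangian subspaces in \cite{MehrP12}. Monotone rotation of such subspaces belongs to Sturm theory \cite{Arno85} and Riccati comparison theory \cite{LancR95}. The Hermitian pencil in Proposition~\ref{prop:exist} is a standard tool of Hamiltonian perturbation theory \cite{AlamBKMM11}. Random perturbations regularize the unstructured eigenvalue problem in \cite{BankGKS23}. What is new is the linear dependence on $1/\gamma$ in (i), and the refinement of the nonsymmetric part of the residual alone in (ii).

The scope of the result should be stated precisely. Our algorithm returns an orthosymplectic similarity, but it is not a Hamiltonian QR iteration. It calls an unstructured Schur routine $\cO(\log(1/u))$ times, a bound that does not depend on $n$. As in \cite{BennKM05,ChuLM07}, the cost of such a routine is counted as $\cO(n^3)$.

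Section~\ref{sec:prelim} fixes the notation and the model of computation. Section~\ref{sec:reg} contains the regularization results, and section~\ref{sec:ric} studies the Riccati equation with a nonsymmetric right-hand side. The algorithms and their error analysis follow in section~\ref{sec:alg}, and section~\ref{sec:concl} concludes.

\section{Notation and preliminaries}\label{sec:prelim}
We write $\|\cdot\|$ for the Euclidean and spectral norms, $B^*$ for the conjugate transpose, and $\prec$, $\preceq$ for the Loewner order. A matrix is \emph{hyperbolic} if it has no eigenvalue on the imaginary axis, and \emph{stable} if all its eigenvalues have negative real part. The distance from $B$ to the non-hyperbolic complex matrices is
\[
\beta(B)=\min_{\omega\in\R}\sigma_{\min}(B-\i\omega I).
\]
For hyperbolic $B$, let $\cS(B)$ be the invariant subspace associated with the left half-plane. It depends holomorphically on $B$.

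The distance $\dist$ between two subspaces is the norm of the difference of their orthogonal projectors. The column space of $\smat{I\\Y}$ is denoted by $\gr(Y)$ and called a \emph{graph}. An $n$-dimensional subspace is a graph exactly when its distance from $\gr(0)$ is less than one, and
\begin{equation}\label{eq:gap}
\dist(\gr(Y),\gr(0))=\|Y\|\big/\sqrt{1+\|Y\|^2}.
\end{equation}
For every complex $Y$, we have
\begin{equation}\label{eq:sim}
\mat{I&0\\-Y&I}H\mat{I&0\\Y&I}=\mat{A+GY&G\\-\cR(Y)&-A^T-YG}.
\end{equation}

Let $\F\in\{\R,\C\}$. A matrix over $\F$ is Hamiltonian if it has the form \eqref{eq:H}, and \emph{orthosymplectic} if $U^*U=I$ and $U^TJU=J$. Transposes are not conjugated in these definitions. If $H$ is Hamiltonian and $U$ is orthosymplectic, then $U^*HU$ is Hamiltonian. A subspace of dimension $n$ on which $y^TJz$ vanishes is \emph{Lagrangian}. If $X$ is a real orthonormal basis of such a subspace, then $[X,J^TX]$ and $[JX,X]$ are orthosymplectic. Real orthosymplectic matrices commute with $J$.

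The following facts are standard. The second is a form of the inertia theorem.

\begin{proposition}\label{prop:basic}
\begin{itemize}
\item[i)] If $H=JM$ is Hamiltonian and hyperbolic, then $\cS(H)$ is Lagrangian, and $y^TMz=0$ for $y,z\in\cS(H)$. If $\cS(H)=\gr(Y)$, then $Y=Y^T$, and $Y$ is real when $H$ is.
\item[ii)] Let a Hermitian form $\kappa$ of signature $(n,n)$ have a negative derivative along every nonzero solution of $y'=By$. Then $B$ is hyperbolic, $\cS(B)$ has dimension $n$, and $\kappa$ is positive definite on $\cS(B)$.
\end{itemize}
\end{proposition}
\begin{proof}
i) As $H$ is similar to $-H^T$, the dimension is $n$. For two solutions of $y'=Hy$, the product $y^TJz$ is constant, and it tends to zero if they start in $\cS(H)$. Moreover, $y^TMz=-y^TJHz$. The assertions on $Y$ follow.

ii) An imaginary eigenvalue would give a solution along which $\kappa$ is constant. Along a nonzero solution in $\cS(B)$, the form decreases to zero, so it is positive. Likewise, it is negative definite on $\cS(-B)$. Both dimensions are therefore at most $n$, and they add up to $2n$.
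\end{proof}

We use the standard model of floating-point arithmetic \cite{High02}: each operation commits an arbitrary relative error of at most $u$, and overflow and underflow are ignored. In particular, no emulation of higher precision is used. Symmetric, skew-symmetric, and Hamiltonian matrices are stored by their independent entries, so they have their structure exactly.

\begin{assumption}\label{ass:schur}
For a matrix $B$ of order at most $2n$, a routine is available that returns $T$ and $\widehat\Omega$ with
\[
\Omega^*(B+F)\Omega=T,\qquad \|F\|\le\eta\|B\|,\qquad \|\widehat\Omega-\Omega\|\le\eta
\]
for some unitary $\Omega$. In its complex version, $T$ is upper triangular, and the diagonal entries with negative real part come first. In its real version, all matrices are real, and $T$ is upper quasi-triangular with no prescribed order.
\end{assumption}

The QR algorithm, followed by eigenvalue swaps, has this property with $\eta=p(n)u$ for a polynomial $p$. It costs $\cO(n^3)$ operations under the customary assumption of $\cO(n)$ sweeps \cite[sections~7.5 and~7.6]{GoluV13}. We take $p$ large enough that $\eta$ also covers the standard error bounds \cite{GoluV13,High02} for the other operations we use. These are normwise errors $\cO(\eta)$ in matrix sums and products, forward errors $\cO(\eta)$ in linear systems and Cholesky factorizations with bounded condition numbers, and backward errors $\cO(\eta)$ in symmetric eigenvalue and singular value decompositions, all relative to the size of the data. Constants hidden in $\cO(\cdot)$ are absolute.

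Finally, let $H$ be scaled so that $\|H\|\le1$. We call $(\widehat U,T,N)$ a \emph{Hamiltonian Schur form of $H$ over $\F$ with backward error $\varepsilon$} if
\begin{equation}\label{eq:be}
U^*(H+E)U=\mat{T&N\\0&-T^T},\qquad \|E\|\le\varepsilon,\qquad \|\widehat U-U\|\le\varepsilon,
\end{equation}
where $U$ is orthosymplectic and $E$ is Hamiltonian over $\F$, and $T$ is upper triangular (quasi-triangular for $\F=\R$). The form is \emph{stable} if $T$ is.

\section{The Hamiltonian Schur form revisited}\label{sec:reg}
In this section, $H$ is a real Hamiltonian matrix, and $H_t=H+tJ=J(M+tI)$.

\subsection{Existence under perturbations}
We first identify the inputs for which the existence of \eqref{eq:HSF} is insensitive to small perturbations.

\begin{proposition}\label{prop:exist}
Let $\gamma>0$. If $H_\gamma$ and $H_{-\gamma}$ both have a real Hamiltonian Schur form, stable or not, then $\beta(H)\ge\gamma$.
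\end{proposition}
\begin{proof}
We have $H-\i\omega I=J(M+\i\omega J)$, and $M+\i\omega J$ is Hermitian. Let $\mu_1\le\dots\le\mu_{2n}$ be its eigenvalues. If $H_t$ has the form \eqref{eq:HSF}, the first block column $X$ of $U$ satisfies $X^T(M+\i\omega J)X=-tI$. By Cauchy's interlacing theorem, $\mu_n\le-t\le\mu_{n+1}$. The choices $t=\pm\gamma$ give $\mu_n\le-\gamma$ and $\mu_{n+1}\ge\gamma$ for every $\omega$.
\end{proof}

\subsection{Regular Hamiltonian matrices}
Our refinement procedure needs more than a lower bound on $\beta(H)$.

\begin{definition}
A Hamiltonian matrix $H$ over $\F$ is \emph{$\delta$-regular} if, for every complex $F$ with $\|F\|<\delta$, the matrix $H+F$ is hyperbolic and $\cS(H+F)=\gr(Y)$ with $\|Y\|\le1$.
\end{definition}

Although $F$ is unstructured here, regularity follows from two symmetric Riccati inequalities.

\begin{lemma}\label{lem:bracket}
Let $\rho>0$, and let real symmetric matrices $Y_-\prec Y_+$ satisfy
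\[
\cR(Y_-)\succeq\rho(I+Y_-^2),\qquad \cR(Y_+)\preceq-\rho(I+Y_+^2).
\]
Then, for every complex $F$ with $\|F\|<\rho$, the matrix $H+F$ is hyperbolic, and $\cS(H+F)=\gr(Y)$ with $\|Y\|\le\frac12\|Y_++Y_-\|+\frac12\|Y_+-Y_-\|$.
\end{lemma}
\begin{proof}
Put $\Delta=Y_+-Y_-\succ0$. Each $y\in\C^{2n}$ splits uniquely as $y=y_++y_-$ with $y_\pm=\smat{I\\Y_\pm}q_\pm$. With $q=q_++q_-$ and $d=q_+-q_-$, the form
\[
\kappa(y)=\re(y_-^*Jy_+)=\re(q_-^*\Delta q_+)=\tfrac14(q^*\Delta q-d^*\Delta d)
\]
has signature $(n,n)$. Both graphs are real and Lagrangian, and $JH=-M$. Hence, along a nonzero solution of $y'=(H+F)y$,
\begin{align*}
\kappa'&=\re\big((y_--y_+)^*Jy'\big)
=y_+^*My_+-y_-^*My_-+\re\big((y_--y_+)^*JFy\big)\\
&\le(\|F\|-\rho)\big(\|y_+\|^2+\|y_-\|^2\big)<0.
\end{align*}
Here we used $y_\pm^*My_\pm=q_\pm^*\cR(Y_\pm)q_\pm$ and $\|y_+-y_-\|\,\|y_++y_-\|\le\|y_+\|^2+\|y_-\|^2$.

By Proposition~\ref{prop:basic}(ii), $H+F$ is hyperbolic, $\cS(H+F)$ has dimension $n$, and its nonzero vectors satisfy $\|\Delta^{1/2}d\|<\|\Delta^{1/2}q\|$. Thus $q\ne0$ and $\|\Delta d\|\le\|\Delta\|\,\|q\|$. The two blocks of $y$ are $q$ and $\frac12(Y_++Y_-)q+\frac12\Delta d$, which proves the claim.
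\end{proof}

In two cases, a fixed perturbation and a fixed change of basis give regularity. Define the orthosymplectic matrices
\[
U_{\R}=\frac1{\sqrt2}\mat{I&-I\\I&I},\qquad U_{\C}=\frac1{\sqrt2}\mat{I&\i I\\\i I&I}.
\]

\begin{corollary}\label{cor:det}
Let $\rho>0$.
\begin{itemize}
\item[i)] If $Q\succeq0\succeq G$, then $U_\R^T\big(H+\rho J\diag(I,-I)\big)U_\R$ is $\rho$-regular.
\item[ii)] For every real Hamiltonian $H$, the matrix $U_\C^*(H+\i\rho J)U_\C$ is $\rho$-regular.
\end{itemize}
\end{corollary}
\begin{proof}
i) For the transformed matrix, $\cR(-I)=2(Q+\rho I)$ and $\cR(I)=2(G-\rho I)$. Apply Lemma~\ref{lem:bracket} with $Y_\pm=\pm I$.

ii) For $y=U_\C\smat{q\\p}$, we have $\kappa(y):=-\i y^*Jy=\|q\|^2-\|p\|^2$. Since $y^*My$ is real, solutions of $y'=(H+\i\rho J+F)y$ satisfy $\kappa'\le2(\|F\|-\rho)\|y\|^2$. Apply Proposition~\ref{prop:basic}(ii).
\end{proof}

\subsection{Regularization by a real shift}
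In general, the subspace $\cS(H_t)$ may move very fast for some $t$. We show that it cannot do so for long.

\begin{lemma}\label{lem:length}
Let $0<\gamma<\beta(H)$, and let $P(t)$ be the orthogonal projector onto $\cS(H_t)$ for $|t|\le\gamma$.
\begin{itemize}
\item[i)] On any interval on which $\cS(H_t)=\gr(Y(t))$, we have $\dot Y(t)\succ0$.
\item[ii)] We have $\int_{-\gamma}^{\gamma}\|\dot P(t)\|\,dt\le\pi n$.
\end{itemize}
\end{lemma}
\begin{proof}
i) The real symmetric matrix $Y=Y(t)$ solves $\cR(Y)+t(I+Y^2)=0$, and $\Lambda=A+(G+tI)Y$ is stable. Differentiation gives $\Lambda^T\dot Y+\dot Y\Lambda=-(I+Y^2)$, so $\dot Y\succ0$ by Lyapunov's theorem.

ii) After a real orthosymplectic change of basis, we may assume that the Lagrangian subspace $\cS(-H)$ is spanned by $\smat{0\\I}$. Then $G=0$ by Proposition~\ref{prop:basic}(i). Suppose that a real vector $y=\smat{0\\p}$ lies in $\cS(H_t)$. For $t\neq0$, the identity $0=y^T(M+tI)y=t\|p\|^2$ gives $p=0$. For $t=0$, this follows from $\cS(H)\cap\cS(-H)=\{0\}$. Therefore $\cS(H_t)=\gr(Y(t))$ on the whole interval.

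Put $C=(I+Y^2)^{-1/2}$. The matrices $X=\smat{I\\Y}C$ and $X_\perp=\smat{-Y\\I}C$ are orthonormal bases of the range and the kernel of $P$. Differentiating $(I-P)\smat{I\\Y}=0$ gives $X_\perp^T\dot PX=C\dot YC$. As $\dot P$ is symmetric and has zero diagonal blocks in these bases, part (i) yields
\[
\|\dot P\|=\|C\dot YC\|\le\tr(C\dot YC)=\frac{d}{dt}\,\tr\arctan Y(t).
\]
The function $\tr\arctan Y(t)$ takes its values in an interval of length $\pi n$.
\end{proof}

\begin{theorem}\label{thm:shift}
Let $\rho>0$ and $\beta(H)>256n\rho$, and put
\begin{equation}\label{eq:shifts}
t_k=(2k-1-256n)\rho,\qquad k=1,\dots,256n.
\end{equation}
More than half of these shifts have the following property: for every complex $F$ with $\|F\|<\rho$, the matrix $H_{t_k}+F$ is hyperbolic, and
\begin{equation}\label{eq:good}
\dist\big(\cS(H_{t_k}+F),\cS(H_{t_k})\big)\le0.052.
\end{equation}
\end{theorem}
\begin{proof}
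The intervals $[t_k-\rho,t_k+\rho]$ tile $[-256n\rho,256n\rho]$. By Lemma~\ref{lem:length}(ii), the integral of $\|\dot P\|$ exceeds $1/40$ on at most $40\pi n<128n$ of them. Take any other interval, and choose real orthosymplectic coordinates with $\cS(H_{t_k})=\gr(0)$. By \eqref{eq:gap}, we have $\cS(H_t)=\gr(Y(t))$ with $\|Y(t)\|\le1/39$ on this interval.

Put $Y_\pm=Y(t_k\pm\rho)$. Lemma~\ref{lem:length}(i) gives $Y_-\prec Y_+$. The Riccati operator of $H_{t_k}$ takes the values $\mp\rho(I+Y_\pm^2)$ at $Y_\pm$. Lemma~\ref{lem:bracket} now shows that $\cS(H_{t_k}+F)=\gr(Y)$ with $\|Y\|\le2/39<0.052$.
\end{proof}

We call a shift with this property \emph{good}.

\begin{remark}\label{rem:shift}
The matrix $H$ itself need not have this property. For $A=\smat{-a&1\\0&-a}$ with small $a>0$ and $G=Q=0$, the distance $\beta(H)$ is of order $a^2$. In contrast, $\dot Y(0)=\int_0^\infty e^{xA^T}e^{xA}\,dx$ has norm at least $1/(4a^3)$.
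\end{remark}

\section{Nonsymmetric Riccati problem}\label{sec:ric}
In this section, $H$ is a $\delta$-regular Hamiltonian matrix over $\F$.

\subsection{Stabilizing solutions}
For complex $R$ with $\|R\|<\delta$, define $H[R]$ and $\cY(R)$ by
\[
H[R]=H+\mat{0&0\\R&0},\qquad \cS(H[R])=\gr(\cY(R)).
\]
We call a complex matrix $Y$ \emph{admissible} if $\|\cR(Y)\|<\delta$ and $A+GY$ is stable.

\begin{lemma}\label{lem:sol}
\begin{itemize}
\item[i)] The matrix $\cY(R)$ is the unique admissible solution $Y$ of $\cR(Y)=R$. It has norm at most one, and $A^T+YG$ is stable. If $R$ is symmetric over $\F$, then so is $\cY(R)$.
\item[ii)] If $\|R\|,\|R'\|\le\delta/2$, then $\|\cY(R)-\cY(R')\|\le2\|R-R'\|/\delta$.
\item[iii)] If $\|\cR\|<\delta$ on a continuous path that contains an admissible matrix, then all matrices on the path are admissible.
\end{itemize}
\end{lemma}
\begin{proof}
i) By \eqref{eq:sim}, $\gr(Y)$ is invariant under $H[R]$ exactly when $\cR(Y)=R$. The eigenvalues of $H[R]$ are then those of $A+GY$ and $-A^T-YG$. The claims follow from regularity and Proposition~\ref{prop:basic}(i).

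ii) For $\|R\|\le\delta/2$ and $\|K\|=1$, the function $z\mapsto\cY(R+zK)$ is holomorphic and bounded by one on $|z|<\delta/2$. Cauchy's estimate bounds its derivative at zero by $2/\delta$. Integrate along the segment from $R$ to $R'$.

iii) The eigenvalues of $A+GY$ are eigenvalues of the hyperbolic matrix $H[\cR(Y)]$, so they cannot reach the imaginary axis.
\end{proof}

\subsection{The scaled correction equation}
For $0<\tau\le1$, put
\[
B(Y,\tau)=\mat{A+GY&\tau G\\0&-A^T-YG}.
\]
Expanding \eqref{eq:Ric} gives
\begin{equation}\label{eq:incr}
\cR(Y+\tau Z)-\cR(Y)=-\tau\mat{-Z&I}B(Y,\tau)\mat{I\\Z}.
\end{equation}
The next theorem shows that $B(Y,\tau)$ inherits regularity uniformly in $\tau$, and that errors made in this matrix enter the residual only with the factor $\tau$.

\begin{theorem}\label{thm:scaled}
Let $Y$ be admissible with $\|\cR(Y)\|\le\delta/4$, let $0<\tau\le1$, and let $F$ be complex with $\|F\|\le\delta/8$. Then $B(Y,\tau)+F$ is hyperbolic, and its stable subspace is $\gr(Z)$ with $\|Z\|\le1/2$. Moreover, $Y+\tau Z$ is admissible, and
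\begin{equation}\label{eq:scaled}
\cR(Y+\tau Z)=\cR(Y)+\tau\mat{-Z&I}F\mat{I\\Z}.
\end{equation}
\end{theorem}
\begin{proof}
Let $R(Z)$ denote the right-hand side of \eqref{eq:scaled}. For $\|Z\|\le1$, we have $\|R(Z)-\cR(Y)\|\le\tau\delta/4$, and hence $\|R(Z)\|\le\delta/2$. By Lemma~\ref{lem:sol}(ii), the continuous map
\[
Z\mapsto\tau^{-1}\big(\cY(R(Z))-Y\big)
\]
sends the closed unit ball into the ball of radius $1/2$. Brouwer's theorem gives a fixed point $Z$. Then $Y'=Y+\tau Z$ is admissible, and \eqref{eq:scaled} holds.

By \eqref{eq:incr} and \eqref{eq:scaled}, the similarity with $\smat{I&0\\Z&I}$ makes $B(Y,\tau)+F$ block upper triangular. Its diagonal blocks are
\[
A+GY'+\Delta_1\quad\text{and}\quad-A^T-Y'G+\Delta_2,\qquad \|\Delta_1\|,\|\Delta_2\|\le\sqrt2\,\|F\|.
\]
It remains to locate their eigenvalues. For $0\le s\le1$, consider
\[
H[R(Z)]+s\mat{I\\Y'}\Delta_1\mat{I&0},\qquad H[R(Z)]+s\mat{0\\I}\Delta_2\mat{-Y'&I}.
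\]
These matrices are within $\delta/2+2\|F\|<\delta$ of $H$, so they are hyperbolic. By \eqref{eq:sim}, their spectra contain those of $A+GY'+s\Delta_1$ and $-A^T-Y'G+s\Delta_2$, respectively. At $s=0$, the first of these spectra lies in the left half-plane and the second in the right one. By continuity the same holds at $s=1$, so $\gr(Z)$ is the stable subspace.
\end{proof}

\section{Schur form computation via defect correction}\label{sec:alg}

\subsection{Computing a symmetric solution}
For a complex square matrix $Y$, put
\[
\Pi Y=\tfrac12\re(Y+Y^T)\quad\text{if }\F=\R,\qquad \Pi Y=\tfrac12(Y+Y^T)\quad\text{if }\F=\C,
\]
and $\Pi^\perp Y=Y-\Pi Y$. Thus $\Pi$ projects onto the symmetric matrices over $\F$, and $\|\Pi Y\|\le\|Y\|$, $\|\Pi^\perp Y\|\le2\|Y\|$. Write $Y=V+W$ with $V=\Pi Y$, and let $\Lambda=A+GV$. Then
\[
\cR(Y)=\cR(V)+\Lambda^TW+W\Lambda+WGW.
\]
Since $\Pi^\perp\cR(V)=0$ and $\Pi(\Lambda^TW+W\Lambda)=0$, it follows that
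\begin{align}
\Pi^\perp\cR(Y)&=\Pi^\perp(\Lambda^TW+W\Lambda+WGW),\label{eq:skewres}\\
\Pi\cR(Y)&=\cR(V)+\Pi(WGW).\label{eq:symres}
\end{align}

The full residual can only be evaluated with an error $\cO(\eta)$, so ordinary refinement stalls at that level. In contrast, every term in \eqref{eq:skewres} contains $W$. If $W$ is stored separately from $V$, this part of the residual is evaluated with an error $\cO(\eta\|W\|)$. Algorithm~\ref{alg:refine} corrects this part only.

\begin{algorithm}[ht]
\caption{Symmetric solution by scaled defect correction}\label{alg:refine}
\begin{algorithmic}[1]
\REQUIRE A Hamiltonian matrix $H$ over $\F$; a power of two $\vartheta\le1/2$; $m\ge1$.
\ENSURE A symmetric matrix $V$ over $\F$.
\STATE Set $Y_0=W_0=0$ and $S_0=Q$.
\FOR{$j=0,\dots,m-1$}
\STATE Set $\tau_j=\vartheta^j$ and form $B_j=\smat{A+GY_j&\ \tau_jG\\-S_j/\tau_j&\ -A^T-Y_jG}$.
\STATE Compute the ordered complex Schur form of $B_j$. With the first $n$ Schur vectors $\smat{X_1\\X_2}$, set $Z_j=X_2X_1^{-1}$.
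\STATE Store $D_j=\Pi(\tau_jZ_j)$ and $W_{j+1}=W_j+\Pi^\perp(\tau_jZ_j)$.
\STATE Evaluate $V_{j+1}=D_0+(D_1+(\cdots+D_j))$ and $Y_{j+1}=V_{j+1}+W_{j+1}$.
\STATE Evaluate $S_{j+1}$ as the right-hand side of \eqref{eq:skewres} with $V_{j+1}$ and $W_{j+1}$.
\ENDFOR
\STATE Return $V=V_m$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:refine}
There is an absolute constant $c_0$ with the following property. Let $H$ be $\delta$-regular with $\|H\|\le3$ and $c_0\eta/\vartheta\le\delta\le1$, and let $\vartheta^{2m}\le\eta$. Then Algorithm~\textup{\ref{alg:refine}}, run in floating-point arithmetic, does not break down. It returns an admissible symmetric matrix $V$ over $\F$ with $\|\cR(V)\|=\cO(\eta)$.
\end{theorem}
\begin{proof}
In this proof, $D_j$ and $W_j$ are the stored matrices. They satisfy $\Pi^\perp D_j=0$ and $\Pi W_j=0$ exactly. The symbols
\[
V_j=\sum_{i<j}D_i,\qquad Y_j=V_j+W_j,\qquad R_j=\cR(Y_j),\qquad S_j=\Pi^\perp R_j\qquad(j\ge1)
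\]
denote exact quantities. No hidden constant below depends on $c_0$ or $j$. We often use that $\cR$ has an absolute Lipschitz constant on the ball of radius two.

We prove by induction that, for an absolute constant $C$ and $1\le j\le m$, the matrix $Y_j$ is admissible, $\|D_i\|\le2\tau_i$ for $i<j$, and
\begin{equation}\label{eq:ind}
\|R_j\|\le C\eta\sum_{i<j}\tau_i,\qquad \|S_j\|\le2C\eta\tau_{j-1}.
\end{equation}

\emph{The first step.} Here $B_0=H$. By Assumption~\ref{ass:schur}, the computed Schur vectors are within $\eta$ of an orthonormal basis of $\cS(H+F)=\gr(Z)$, where $\|F\|\le3\eta$ and $\|Z\|\le1$. The upper block of this basis has an inverse of norm at most $\sqrt2$. Therefore the computed $Z_0$, and also $Y_1$, equal $Z+\cO(\eta)$. By \eqref{eq:sim}, we have $\cR(Z)=\smat{-Z&I}F\smat{I\\Z}$, which has norm at most $6\eta$. Replacing $F$ by $sF$, $0\le s\le1$, joins $Z$ to $\cY(0)$ by a path with the same residual bound. We append the segment from $Z$ to $Y_1$ and apply Lemma~\ref{lem:sol}(iii). Thus $Y_1$ is admissible, $\|D_0\|\le2$, and $\|R_1\|=\cO(\eta)$.

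\emph{The later steps.} Suppose the claim holds for $j$. For $c_0\ge32C$, the bounds \eqref{eq:ind} imply
\begin{equation}\label{eq:weak}
\|R_j\|\le\delta/4,\qquad \|S_j\|\le\delta\tau_j/16,\qquad\text{where }\tau_j=\vartheta^j.
\end{equation}
Up to \eqref{eq:step}, we use \eqref{eq:weak} and not \eqref{eq:ind}, so the hidden constants do not depend on $C$ either. Since $\cY(\Pi R_j)$ is symmetric over $\F$, Lemma~\ref{lem:sol}(ii) gives
\begin{equation}\label{eq:W}
\|W_j\|=\big\|\Pi^\perp\big(\cY(R_j)-\cY(\Pi R_j)\big)\big\|\le4\|S_j\|/\delta\le\tau_j/4.
\end{equation}
The partial sum $D_i+\dots+D_{j-1}$ has norm at most $4\tau_i$. Hence $V_j$ and $Y_j$ are evaluated with an error $\cO(\eta\sum_i\tau_i)=\cO(\eta)$. By \eqref{eq:skewres} and \eqref{eq:W}, the matrix $S_j$ is evaluated with an error $\cO(\eta\tau_j)$. Consequently, the computed Schur form of $B_j$ is exact for $B(Y_j,\tau_j)+F$, where
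\[
F=\mat{0&0\\-S_j/\tau_j&0}+\cO(\eta),\qquad \|F\|\le\delta/16+\cO(\eta)\le\delta/8
\]
for large $c_0$.

Let $Z$ be the matrix from Theorem~\ref{thm:scaled}. As in the first step, the computed $Z_j$ equals $Z+\cO(\eta)$. All operands in line~5 have norm $\cO(\tau_j)$, so $\|D_j\|\le2\tau_j$ and
\[
Y_{j+1}=Y_j+\tau_jZ+\cO(\eta\tau_j).
\]
The matrix $Y_j+\tau_jZ$ is admissible with a residual of norm at most $\delta/2$. By Lemma~\ref{lem:sol}(iii), $Y_{j+1}$ is admissible too. Finally, \eqref{eq:scaled} gives
\begin{equation}\label{eq:step}
R_{j+1}=R_j-S_j+\cO(\eta\tau_j)=\Pi R_j+\cO(\eta\tau_j).
\end{equation}
We choose $C$ to dominate the constants in \eqref{eq:step} and in the first step. Then \eqref{eq:ind} holds for $j+1$, and the induction is complete.

\emph{The returned matrix.} We have $\|R_m\|\le2C\eta$, and \eqref{eq:W} with $j=m$ gives $\|W_m\|^2\le\eta$. By \eqref{eq:symres}, $\cR(V_m)=\cO(\eta)$. For $0\le s\le1$,
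\[
\cR(V_m+sW_m)=(1-s)\cR(V_m)+sR_m-s(1-s)W_mGW_m=\cO(\eta).
\]
The returned matrix is symmetric and equals $V_m+\cO(\eta)$. Its residual is therefore $\cO(\eta)$, and it is admissible by Lemma~\ref{lem:sol}(iii).
\end{proof}

\subsection{Computing suitable coordinates}\label{subsec:frame}
A good shift $t$ yields a regular matrix once $\cS(H_t)$ has been moved near $\gr(0)$. A rough approximation is enough, and we obtain it as follows. Let $X$ consist of the first $n$ vectors of the ordered complex Schur form of $H_t$. Let $\smat{X_1\\X_2}$ be an orthonormal basis for the $n$ largest eigenvalues of the real symmetric matrix $\re(XX^*)$. Compute the unitary polar factor $\Theta$ of $X_1+\i X_2$ from a singular value decomposition, and put
\begin{equation}\label{eq:frame}
U_0=\mat{\re\Theta&-\im\Theta\\\im\Theta&\re\Theta}.
\end{equation}

\begin{lemma}\label{lem:frame}
The computed matrix \eqref{eq:frame} is within $\cO(\eta)$ of a real orthosymplectic matrix $U_0$. If $t$ is good, $\|H_t\|\le2$, $\rho\le1$, and $\rho/\eta$ exceeds a large absolute constant, then $U_0^TH_tU_0$ is $\rho$-regular.
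\end{lemma}
\begin{proof}
The computed polar factor is within $\cO(\eta)$ of the exact polar factor $\Theta$ of a matrix perturbed by $\cO(\eta)$. This proves the first claim.

Let $t$ be good, and let $P$ project orthogonally onto $\cS(H_t)$. By \eqref{eq:good}, the symmetric eigenvalue decomposition is exact for a matrix within $0.053$ of $P$. By Weyl's inequality, that matrix is within $0.053$ of the projector onto its dominant $n$-dimensional eigenspace. This eigenspace thus has distance at most $0.106$ from $\cS(H_t)$. Its orthonormal basis is then within $\sqrt2\cdot0.106<0.15$ of a real orthonormal basis $X_0$ of $\cS(H_t)$.

Since $\cS(H_t)$ is Lagrangian, $\Theta_0=\smat{I&\i I}X_0$ is unitary. The matrix with polar factor $\Theta$ is within $0.15\sqrt2+\cO(\eta)\le0.22$ of $\Theta_0$. As a polar factor is a nearest unitary matrix, $\|\Theta-\Theta_0\|\le0.44$. So the span of the first block column of $U_0$ has distance at most $0.44+0.052<1/\sqrt2$ from $\cS(H_t+F)$ whenever $\|F\|<\rho$. Regularity follows from \eqref{eq:gap}.
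\end{proof}

\subsection{Computing the Hamiltonian Schur form}
Let $V$ be symmetric over $\F$, let $I+V^*V=LL^*$ be a Cholesky factorization, and put $K=L^{-*}$. Direct multiplication shows that
\begin{equation}\label{eq:U1}
U_1=\mat{I&-\overline V\\V&I}\diag(K,\overline K)
\end{equation}
is orthosymplectic. Its first block column spans $\gr(V)$. We can now state the complete method.

\begin{algorithm}[ht]
\caption{Hamiltonian Schur form}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE A real Hamiltonian matrix $H$ with $\|H\|\le1$; parameters $\rho,\vartheta,m$.
\ENSURE A triple $(\widehat U,T,N)$ or, in variant (a), a report of failure.
\STATE Choose one of three variants:\\
(a) $\F=\R$, $H_*=H_t$ with $t$ drawn uniformly from \eqref{eq:shifts}, and $U_0$ from \eqref{eq:frame};\\
(b) $\F=\R$, $H_*=H+\rho J\diag(I,-I)$, and $U_0=U_\R$;\\
(c) $\F=\C$, $H_*=H+\i\rho J$, and $U_0=U_\C$.
\STATE Form $\widetilde H=U_0^*H_*U_0$, and apply Algorithm~\ref{alg:refine} to it to obtain $V$.
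\STATE In variant (a), report failure after a breakdown, or if $\|V\|>2$, or if the residual $\widetilde\cR(V)$ for $\widetilde H$ has norm greater than $\rho$.
\STATE Form $U_1$ as in \eqref{eq:U1} and the first block row $[A_1,G_1]$ of $U_1^*\widetilde HU_1$.
\STATE Compute a Schur form $T=\Omega^*A_1\Omega$ over $\F$. In variant (a), report failure if $T$ is not stable.
\STATE Return $\widehat U=U_0U_1\diag(\Omega,\overline\Omega)$, $T$, and $N=\Omega^*G_1\overline\Omega$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $H$ be a real Hamiltonian matrix with $\|H\|\le1$, let $\vartheta\le1/2$ be a power of two, and put
\[
\rho=\frac{c\,\eta}{\vartheta},\qquad m=\Big\lceil\frac{\log\eta}{2\log\vartheta}\Big\rceil.
\]
Assume that $256n\rho\le1$. Algorithm~\textup{\ref{alg:main}} makes at most $m+2$ calls to the Schur routine and $\cO(mn^3+m^2n^2)$ further operations. In floating-point arithmetic, it has the following properties.
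\begin{itemize}
\item[i)] Every triple returned by variant \textup{(a)} is a stable real Hamiltonian Schur form of $H$ with backward error $258n\rho$. If $\beta(H)>256n\rho$, a triple is returned with probability greater than $1/2$. If $\beta(H)\le256n\rho$, one of the matrices $H\pm257n\rho J$ has no real Hamiltonian Schur form.
\item[ii)] If $Q\succeq0\succeq G$, variant \textup{(b)} returns a stable real Hamiltonian Schur form of $H$ with backward error $2\rho$. The blocks of $H+E$ satisfy the same sign conditions, strictly.
\item[iii)] For every $H$, variant \textup{(c)} returns a stable Hamiltonian Schur form of $H$ over $\C$ with backward error $2\rho$.
\end{itemize}
\end{theorem}
\begin{proof}
The operation count is read off from the two algorithms. The term $m^2n^2$ comes from the sums in line~6 of Algorithm~\ref{alg:refine}.

\emph{The backward error.} The stored matrix $\widetilde H$ is Hamiltonian over $\F$. It equals $U_0^*H_*U_0+\cO(\eta)$ for an exactly orthosymplectic $U_0$, and $\|\widetilde H\|\le3$. Suppose that $\|V\|\le3$, and let $U_1$ be the exact matrix \eqref{eq:U1}. It is computed with an error $\cO(\eta)$. By \eqref{eq:sim}, the lower left block of $U_1^*\widetilde HU_1$ is $-K^T\widetilde\cR(V)K$, where $\|K\|\le1$.

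Let $\Omega$ be the exact unitary factor in Assumption~\ref{ass:schur}, put $U=U_0U_1\diag(\Omega,\overline\Omega)$, and define $E$ by the equation in \eqref{eq:be}. Since $U$ is orthosymplectic and the stored $N$ is symmetric, $E$ is Hamiltonian over $\F$. Lines~4--6 discard the lower left block and otherwise commit errors $\cO(\eta)$. Therefore
\begin{equation}\label{eq:final}
\|H+E-H_*\|\le\|\widetilde\cR(V)\|+\cO(\eta),\qquad \|\widehat U-U\|=\cO(\eta).
\end{equation}
If variant (a) passes the tests in line~3, then $\|V\|\le3$ and $\|\widetilde\cR(V)\|\le2\rho$, allowing for rounding in the tests. Since $|t|\le(256n-1)\rho$, the first claim in (i) follows from \eqref{eq:final} for large $c$.

\emph{The regular case.} Suppose that $U_0^*H_*U_0$ is $\rho$-regular. For large $c$, the matrix $\widetilde H$ is then $\delta$-regular with $\delta=\rho/2\ge c_0\eta/\vartheta$. By Theorem~\ref{thm:refine}, $V$ is admissible, $\|V\|\le1$, and $\widetilde\cR(V)=\cO(\eta)$. So the tests in line~3 are passed, and \eqref{eq:final} gives
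\begin{equation}\label{eq:close}
\|H+E-H_*\|=\cO(\eta)<\rho.
\end{equation}
To see that $T$ is stable, transform $\widetilde H[\widetilde\cR(V)]$ by $U_1\diag(\Omega,\overline\Omega)$. The result is block upper triangular, and its leading block is stable because $V$ is admissible. Both this matrix and the computed form are within $\cO(\eta)<\delta$ of the same unitary transform of $\widetilde H$. The segment between them thus consists of hyperbolic block triangular matrices, and so $T$ is stable.

\emph{The three variants.} The regular case always occurs in (ii) and (iii), by Corollary~\ref{cor:det}. Together with \eqref{eq:close}, this proves both statements, including the strict signs in (ii). If $\beta(H)>256n\rho$, it occurs in variant (a) for more than half of the shifts, by Theorem~\ref{thm:shift} and Lemma~\ref{lem:frame}. The last claim in (i) is Proposition~\ref{prop:exist}.
\end{proof}

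The choice $\vartheta=1/2$ answers the question of Paige and Van Loan.

\begin{corollary}\label{cor:main}
In the setting of Theorem~\textup{\ref{thm:main}}, let $\eta=p(n)u$ and $\vartheta=1/2$. Run variant \textup{(a)} independently at most $r$ times. Output the first triple obtained or, if all runs fail, the answer that no real Hamiltonian Schur form exists. With probability at least $1-2^{-r}$, the output is correct for a real Hamiltonian matrix at distance $\cO(n\,p(n)\,u)$ from $H$. A triple, once output, is always correct in this sense. Each run makes at most $\frac12\log_2(1/u)+3$ calls to the Schur routine, and so costs $\cO(n^3)$ operations at any fixed precision.
\end{corollary}
\begin{proof}
If $\beta(H)>256n\rho$, all $r$ runs fail with probability less than $2^{-r}$. Otherwise, either answer is correct for a nearby matrix by Theorem~\ref{thm:main}(i).
\end{proof}

\begin{remark}
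The parameter $\vartheta$ trades work for accuracy. With $\vartheta\approx\eta^{1/(2m)}$, the $m$ steps give $\rho=\cO(\eta^{1-1/(2m)})$. For $m=1$, the method is Laub's method with symmetrization, applied to the regularized matrix, and the bound is of order $\sqrt\eta$. In double precision, $\vartheta=1/16$ requires $m\le7$.
\end{remark}

\begin{remark}
Part \textup{(ii)} covers the Hamiltonian matrices of linear-quadratic control with semidefinite weights. It assumes neither stabilizability nor detectability, and it allows eigenvalues on the imaginary axis. Part \textup{(iii)} includes the positive-definite Hamiltonian matrices of \textup{\cite{SAGS21}}, which have no real Hamiltonian Schur form. There the numbers $\pm T_{jj}$ are the exact eigenvalues of $J(M+\Delta)$ with a complex symmetric $\Delta$ of norm at most $2\rho$.
\end{remark}

\section{Conclusion}\label{sec:concl}
We have reduced the strongly backward stable computation of the Hamiltonian Schur form to a number of unstructured Schur decompositions that depends only on the precision. The real form is obtained whenever its existence survives perturbations of the size of the backward error, and always in the semidefinite case. The proof combines a bound on the total rotation of the stable subspace with a refinement of the nonsymmetric part of the Riccati residual.

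Our results are theoretical: the constants are not optimized, and we report no experiments. Two questions remain open. The first is whether variant (a) can be made deterministic without trying all $256n$ shifts. The second is whether a partial real Schur form can be computed with a real Hamiltonian backward error when eigenvalues stay on the imaginary axis under perturbation.

\end{document}
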